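\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newenvironment{definition}{\par\medskip\noindent{\bf Definition.}}{\par\medskip}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\N{{\mathcal N}}
\def\P{{\mathcal P}}
\def\Q{{\mathcal Q}}
\def\W{{\mathcal W}}
\def\diam{\operatorname{diam}}
\def\loc{{\rm loc}}
\def\htop{h_{\rm top}}

\begin{document}

\title[Piecewise Analytic Surface Homeomorphisms]
{Measures of Maximal Entropy for Piecewise Analytic Surface Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For piecewise analytic surface homeomorphisms of positive topological entropy we prove that the number of ergodic measures of maximal entropy is finite and non--zero, and equal to one if the map is transitive. No cone field is assumed, and nothing is assumed about recurrence to the singular set. The same holds for equilibrium states of H\"older potentials with a pressure gap. We also show that, for piecewise $C^{1+}$ homeomorphisms, typical orbits of every ergodic measure of positive entropy approach the singular set subexponentially. The results apply to nonlinear Lozi maps and to convex billiards whose curvature has jumps.
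\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

In low dimensions, positive topological entropy is often enough to force the number of ergodic measures of maximal entropy to be finite. On the interval this was shown by Hofbauer \cite{Ho} for piecewise monotone maps and by Buzzi \cite{Bu1} for $C^\infty$ maps. For $C^\infty$ surface diffeomorphisms such measures exist by Newhouse \cite{Ne}. Sarig \cite{Sa} proved that there are countably many, and Buzzi, Crovisier and Sarig \cite{BCS} that there are finitely many, with only one in the transitive case. Recently Lin and Tian \cite{LT} showed that a transitive $C^{1+\alpha}$ surface diffeomorphism of positive entropy has at most one.

Less is known for surface maps with singularities. Dispersing billiards, which have invariant cones, are treated in \cite{BD,CD}. Without cones, finiteness was proved by Buzzi \cite{Bu2} for piecewise \emph{affine} homeomorphisms. He proposed to go on to more general classes, and noted that his method also covers projective branches. It relies on the convexity of cylinder sets, which is lost for other branches. The general theory of maps with singularities \cite{KS,LM,LOP} is developed for \emph{adapted} measures, those for which the logarithm of the distance to the singular set is integrable. A measure of maximal entropy is not known in advance to have this property, and positive entropy does not imply it for billiards \cite{CDLZ}. To our knowledge, the finiteness problem has therefore been open even for the family
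\[
(x,y)\mapsto (1-c_1|x|-c_2x^2+by,\ x),
\]
which lies between the Lozi and H\'enon families.

In this paper we solve the problem for all piecewise analytic surface homeomorphisms. If the entropy is positive, then there are finitely many ergodic measures of maximal entropy, at least one, and exactly one if the map is transitive. Moreover, $f^n$ has at least $ce^{n\htop(f)}$ fixed points for all large $n$ in an arithmetic progression. This is Theorem~\ref{thm:mme}. It also holds for $C^\infty$ branches when the number of cylinders meeting at a point grows subexponentially, so it contains the finiteness theorems for measures of maximal entropy of both \cite{Bu2} and \cite[Main Theorem]{BCS}. Theorems~\ref{thm:transitive} and~\ref{thm:finite} are the corresponding results for equilibrium states. As an application we obtain finiteness for convex $C^1$ billiard tables made of analytic arcs of positive curvature, such as the ovals of Benettin and Strelcyn \cite{BS}. Without invertibility, both existence and finiteness fail for piecewise affine surface maps, see \cite{Bu2,Bu3}.

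The step that removes the singularities is Theorem~\ref{thm:slow}: for \emph{every} ergodic measure of positive entropy, typical orbits approach the singular set subexponentially. This is weaker than adaptedness, but it is enough for Pesin theory. We first construct invariant curves for the extended branches, ignoring the singular set. A singular arc is transverse to at least one of the two invariant directions, so very close approaches to it would make a typical point an extreme point of its own stable or unstable set. Positive entropy rules this out. The last observation is used in the affine case in \cite{Bu2}.

After that we use neither a symbolic coding nor transverse intersections. We take the quadrilaterals bounded by stable and unstable curves from \cite{BCS}, as well as the strategy of combining them with semicontinuity of entropy or with transitivity. Two devices in our comparison of equilibrium states appear, for diffeomorphisms, in \cite{LT}: topological passages between rectangles, and the use of Birkhoff sums to locate the time at which an orbit switches from one measure to the other. We finish the comparison with a generating function. Each equilibrium state gives it a singularity of order one, two linked states would give one of order two, and the pressure allows only order one. We do not know whether the condition on cylinders can be dropped for $C^\infty$ branches, and we do not discuss mixing properties.

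The paper is arranged as follows. Section~\ref{sec_maps} defines the class of maps and shows that entropy is upper semicontinuous. Section~\ref{sec_slow} deals with the approach to the singular set. In Section~\ref{sec_boxes} we construct boxes and strips, and in Section~\ref{sec_count} we count the strips. The main theorems are proved in Section~\ref{sec_main}. The appendix shows that the billiard maps belong to our class.

\section{Piecewise Smooth Homeomorphisms}\label{sec_maps}

Let $M$ be a connected $C^\infty$ surface without boundary, with a complete Riemannian metric. We write $C^{1+}$ for `$C^{1+\alpha}$ for some $\alpha\in(0,1]$'. Smooth arcs are always compact, embedded and regular.

\begin{definition}
Let $\{U_a\}$ be a locally finite family of pairwise disjoint, relatively compact open subsets of $M$, indexed by positive integers, such that each $\partial U_a$ is contained in finitely many $C^{1+}$ arcs. Put
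\[
X=\bigcup_a\overline{U_a},\qquad \Sigma=\bigcup_a\partial U_a .
\]
We call $\Sigma$ the \emph{singular set}. A homeomorphism $f:X\to X$ is
\begin{itemize}
\item \emph{piecewise $C^{1+}$} (\emph{piecewise $C^\infty$}) if each $f|_{\overline{U_a}}$ extends to a $C^{1+}$ ($C^\infty$) diffeomorphism $f_a$ from a neighbourhood of $\overline{U_a}$ onto an open subset of $M$;
\item \emph{piecewise analytic} if $M$ and the $f_a$ are real analytic and the $U_a$ are subanalytic.
\end{itemize}
\end{definition}

For subanalytic pieces the condition on $\partial U_a$ is automatic, by Puiseux's theorem; cusps and tangencies are allowed. By invariance of domain, $f$ preserves the interior of $X$.

{\bf Running assumptions:} The map $f$ is piecewise $C^{1+}$, and its non--wandering set $\Omega$ is compact and non--empty. This holds whenever $X$ is compact.

Every invariant probability measure $\mu$ is carried by $\Omega$. We write $h(\mu)$ for its entropy and $\htop(f)$ for the topological entropy of $f|_\Omega$. The set $\A$ of indices with $\overline{U_a}\cap\Omega\ne\emptyset$ is finite, and we fix one H\"older exponent $\alpha$ for these pieces and branches. Let
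\[
d_n(x,y)=\max_{0\le j<n}d(f^jx,f^jy),\qquad B_n(x,\delta)=\{y\in\Omega:d_n(x,y)\le\delta\},
\]
and $S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ f^j$.

For a word $w=w_0\dots w_{n-1}$ let $U_w=\bigcap_{j<n}f^{-j}(U_{w_j})$. Let $m_n$ be the largest number of words of length $n$ for which the sets $\overline{U_w}$ have a common point in $\Omega$. We consider the condition
\begin{equation}\label{M}
\lim_{n\to\infty}\tfrac1n\log m_n=0. \tag{M}
\end{equation}
It is trivial for a diffeomorphism of a closed surface, where there is one piece. In the affine case the next lemma is an observation of Newhouse, see \cite{Bu2}.

\begin{lemma}\label{lem:mult}
Piecewise analytic homeomorphisms satisfy \eqref{M}.
\end{lemma}

\begin{proof}
The sets $f^{-j}(\Sigma)$ and $\Sigma_n=\bigcup_{0\le j<n}f^{-j}(\Sigma)$ are closed and subanalytic, of dimension at most one. Near any of its points, such a set consists of finitely many half--branches issuing from that point. Let $K\ge1$ bound the number of half--branches of $\Sigma$ at points of $\Omega$. As $f^j$ is a homeomorphism, $f^{-j}(\Sigma)$ has as many half--branches at $x\in\Omega$ as $\Sigma$ has at $f^jx$. So $\Sigma_n$ cuts a small disc around $x$ into at most $Kn$ components. The sets $U_w$ with $|w|=n$ are open and disjoint, and their boundaries lie in $\Sigma_n$. Each one that accumulates at $x$ therefore contains one of these components, and $m_n\le Kn$.
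\end{proof}

We say that $f$ is \emph{asymptotically $h$--expansive} if
\begin{equation}\label{AE}
\parbox{0.82\textwidth}{for every $\eta>0$ there is $\delta>0$ such that for every $\rho>0$ there is $C$ for which each $B_n(x,\delta)$, $x\in\Omega$, $n\ge1$, is covered by at most $Ce^{\eta n}$ sets of $d_n$--diameter $\le\rho$.} \tag{AE}
\end{equation}
This property makes $\mu\mapsto h(\mu)$ upper semicontinuous \cite{Mi}. It does not depend on the metric and passes to compact invariant subsets. Every $C^\infty$ self--map of a compact manifold has it, by Yomdin's theory \cite{Yo,Bu1}.

\begin{proposition}\label{prop:AE}
If $f$ is piecewise $C^\infty$ and satisfies \eqref{M}, then it satisfies \eqref{AE}.
\end{proposition}

\begin{proof}
As in \cite{Bu2}, we attach itineraries to points. Let $\hat\Omega$ be the compact set of $(x,\underline a)\in\Omega\times\A^\Z$ such that $f^{-n}x\in\overline{U_{a_{-n}\dots a_n}}$ for all $n\ge0$. Let $\hat f$ act by $f$ and the shift. For each $n$ the sets $U_w$, $|w|=n$, form a locally finite family with dense union in $X$. So $\hat\Omega$ projects onto $\Omega$.

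Identify the shift with a horseshoe of a $C^\infty$ diffeomorphism $g$ of $S^2$. Near the part of $\hat\Omega\subset M\times S^2$ where $a_0=a$, the map $\hat f$ extends to $f_a\times g$. Embed $M\times S^2$ in a Euclidean space, and use a tubular neighbourhood and a cut--off function. This makes $\hat f$ the restriction of a $C^\infty$ self--map of a large torus. Hence $\hat f$ satisfies \eqref{AE}.

Given $\eta$, let $\hat\delta$ be the corresponding constant for $\hat f$, and take $k$ with $m_k\le e^{\eta k}$. Choose an integer $b$ and $\delta>0$ with two properties. First, points of $\hat\Omega$ are $\hat\delta$--close if their projections are $2\delta$--close and their itineraries agree on $[-b,b]$. Second, a subset of $\Omega$ of diameter $\le2\delta$ meets at most $m_k$ of the sets $\overline{U_w}$, $|w|=k$.

The points over $B_n(x,\delta)$ then have at most $(\#\A)^{2b+k}e^{\eta n}$ itineraries on $[-b,n+b)$. Those with a given itinerary lie in one Bowen ball for $\hat f$ of length $n$ and radius $\hat\delta$. Covering these balls and projecting gives \eqref{AE} with $2\eta$ in place of $\eta$.
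\end{proof}

\section{Approaching the singular set}\label{sec_slow}

For $x\in\Omega$ let $a(x)$ be the least $a$ with $x\in\overline{U_a}$, and let $\P_0$ be the finite partition of $\Omega$ by the value of $a(x)$. Put $Df(x)=Df_{a(x)}(x)$. This defines a measurable cocycle $Df^n$ over $f$, also at singular points. Let $\lambda^-\le\lambda^+$ be its exponents for an ergodic measure $\mu$. For any partition $\P$ write $\P^n=\bigvee_{j=0}^{n-1}f^{-j}\P$. Ruelle's argument \cite{Ru} applies to this cocycle.

\begin{lemma}\label{lem:ruelle}
We have $h(\mu)\le2\max\{\lambda^+,0\}$ and $h(\mu)\le2\max\{-\lambda^-,0\}$.
\end{lemma}

\begin{proof}
Let $\Q_\rho$ be the Voronoi partition of $\Omega$ given by a maximal $\rho$--separated set. Its cells have diameter $\le2\rho$. For $1\le t\le1/\rho$, a set of diameter $t\rho$ meets at most $Ct^2$ cells, with $C$ independent of $t$ and $\rho$.

Fix $k$. As $\rho\to0$ we have $H(\P_0^k|\Q_\rho)\to0$. On an element of $\P_0^k$ the map $f^k$ is one composition of branches. So for small $\rho$ it maps the element of $\P_0^k\vee\Q_\rho$ containing $x$ to a set of diameter at most $4\rho\max\{1,\|Df^k(x)\|\}$. Therefore
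\[
k\,h(\mu)\le\limsup_{\rho\to0}H(f^{-k}\Q_\rho|\Q_\rho)\le\log(16C)+2\int\log^+\|Df^k\|\,d\mu .
\]
Divide by $k$ and let $k\to\infty$. The second inequality follows by reversing time.
\end{proof}

From now on, $\mu$ is ergodic with $h(\mu)>0$. It has no atoms, and $\lambda^-<0<\lambda^+$.

\begin{theorem}\label{thm:slow}
Let $f$ be piecewise $C^{1+}$, and let $\mu$ be ergodic with $h(\mu)>0$. Then $\mu(\Sigma)=0$, and
\[
\lim_{n\to\pm\infty}\frac1n\log^+\frac1{d(f^nx,\Sigma)}=0\qquad\text{for $\mu$--a.e.\ }x.
\]
\end{theorem}

The proof needs Pesin charts for the extended branches, and a partition that fits them.

{\bf Charts:} Write points of $\R^2$ as $p=(u,s)$, with $|p|=\max\{|u|,|s|\}$. The Oseledets--Pesin reduction and the construction of Lyapunov charts \cite[Theorems S.2.10 and S.3.1]{KH} use only the cocycle and uniform $C^{1+\alpha}$ bounds for $f_{a(x)}^{\pm1}$ on balls of a fixed radius. After cutting off the nonlinear terms, they give the following.

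There are $\lambda>0$ and $\Lambda>2$ such that for every small $\eps>0$ there are, on an invariant set of full measure, a measurable function $r$ with values in $(0,1)$, a measurable family of linear isomorphisms $L_x:\R^2\to T_xM$, and $C^1$ diffeomorphisms $F_x$ of $\R^2$ fixing $0$, with these properties.
\begin{enumerate}
\item[(C1)] $e^{-\eps}\le r(fx)/r(x)\le e^\eps$.
\item[(C2)] $\Psi_x=\exp_x\circ L_x$ embeds $[-1,1]^2$, and $r(x)|p-q|\le d(\Psi_xp,\Psi_xq)\le|p-q|$ there. The set $\N(x)=\Psi_x([-r(x),r(x)]^2)$ contains the closed ball of radius $r(x)^2$ around $x$.
\item[(C3)] On $[-r(x),r(x)]^2$ we have $|F_x|\le1$ and $f_{a(x)}\circ\Psi_x=\Psi_{fx}\circ F_x$.
\item[(C4)] $DF_x(0)={\rm diag}(\chi^u_x,\chi^s_x)$, where $|\chi^u_x|$ and $|\chi_x^s|^{-1}$ lie in $[e^{2\lambda},\Lambda-1]$. The nonlinear part $\Phi$ of $F_x$, and that of $F_x^{-1}$, is $\eps$--Lipschitz and satisfies $|\Phi(p)|\le|p|^{1+\alpha}/r(x)$.
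\end{enumerate}
We fix $\eps$ small, and in particular $2\eps<\alpha\lambda$. All arguments based on these charts remain valid when time is reversed and $u$, $s$ are exchanged.

A \emph{model orbit} over $x$ is a sequence with $p_{j+1}=F_{f^jx}(p_j)$. Call a vector \emph{flat} if $|s|\le|u|$, and \emph{steep} otherwise. By (C4), a flat difference of two model orbits stays flat in forward time and grows by a factor of at least $e^\lambda$ at each step. A steep difference stays steep in backward time and grows at the same rate. Hence any two model orbits satisfy
\begin{equation}\label{eq:cone}
|p_j-q_j|\le\max\{e^{-\lambda j}|p_0-q_0|,\ e^{-\lambda(n-j)}|p_n-q_n|\},\qquad0\le j\le n.
\end{equation}
By the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH}, the points with bounded backward model orbit over $x$ form a $C^1$ graph $\W^u_x$ over the $u$--axis. It passes through $0$ and has slope at most $1/100$. The graph $\W^s_x$ over the $s$--axis is defined in the same way. So far these curves belong to the extended branches, and need not be invariant curves of $f$.

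The partition in the next lemma is constructed as in \cite{Ma,LY}. We use the Brin--Katok theorem \cite{BK} in this form: for each $\eta>0$ there is $\rho>0$ such that, for a.e.\ $x$ and all large $n$, $\mu(B_n(x,\rho))\le e^{-n(h(\mu)-\eta)}$.

\begin{lemma}\label{lem:partition}
Let $0<\eta<h(\mu)$, and let $\mathcal Z$ be a finite Borel partition of $\Omega$. There are $\rho>0$, a measurable partition $\xi$ with conditional measures $\mu_x$, a set $G$ with $\mu(G)>0$, and $n_0$, such that for all $x\in G$:
\begin{enumerate}
\item[(a)] if $y\in\xi(x)$ and $j\ge0$, then $f^{-j}y\in\N(f^{-j}x)$, and $f^{-j}y$ and $f^{-j}x$ lie in the same element of $\P_0\vee\mathcal Z$;
\item[(b)] $\mu_x(G\cap B_n(x,\rho))\le e^{-n(h(\mu)-\eta)}$ for $n\ge n_0$.
\end{enumerate}
In particular, the measures $\mu_x|_G$ have no atoms.
\end{lemma}

\begin{proof}
Let $2\rho$ be the radius given by the Brin--Katok theorem for $\eta/3$. Take $r_0$ such that $B=\{r\ge r_0\}$ has positive measure, and let $\tau$ be the first return time to $B$ under $f^{-1}$. Let $\Lambda_0\ge1$ be a Lipschitz constant for $f^{-1}$ on each $f(\overline{U_a})$, $a\in\A$, and put $\Lambda_1=e^{2\eps}\Lambda_0$.

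Cut $\{x\in B:\tau(x)=n\}$ into at most $C\Lambda_1^{2n}$ sets of diameter $\le r_0^2\Lambda_1^{-n}$. These sets and $\Omega\setminus B$ form a partition, which has finite entropy because $\tau$ is integrable. Let $\P$ be its join with $\P_0$, with $\mathcal Z$, and with a finite partition of diameter $\le\rho$. Put $\xi=\bigvee_{j\ge0}f^j\P$.

Let $y\in\xi(x)$, $f^{-i}x\in B$ and $0\le l<\tau(f^{-i}x)$, where $i\ge0$. The two backward orbits use the same branches, so
\[
d(f^{-i-l}y,f^{-i-l}x)\le r_0^2e^{-2\eps l}\le r(f^{-i-l}x)^2 .
\]
This gives (a) for a.e.\ $x\in B$.

Let $h'=h(\mu,\P)=H(f^{-1}\P|\xi)$. The function $-\log\mu_x(\P^n(x))$ is a Birkhoff sum, of length $n-1$, of the conditional information $I(f^{-1}\P|\xi)$. By the theorems of Birkhoff, Shannon--McMillan--Breiman and Brin--Katok, there are $n_0$ and $G\subset B$ of positive measure such that, for $x\in G$ and $n\ge n_0$,
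\begin{gather*}
\mu_x(\P^n(x))\le e^{-n(h'-\eta/3)},\qquad \mu(\P^n(x))\ge e^{-n(h'+\eta/3)},\\
\mu(B_n(x,2\rho))\le e^{-n(h(\mu)-\eta/3)}.
\end{gather*}
The elements of $\P^n$ meeting $G\cap\xi(x)\cap B_n(x,\rho)$ lie in $B_n(x,2\rho)$, so there are at most $e^{n(h'-h(\mu)+2\eta/3)}$ of them. Each has $\mu_x$--measure at most $e^{-n(h'-\eta/3)}$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Near $\Omega$, the set $\Sigma$ is covered by finitely many short $C^{1+\alpha}$ arcs, so it suffices to treat one such arc $\Gamma$. Take a compactly supported $C^{1+\alpha}$ function $\zeta$ on $M$ that vanishes on $\Gamma$ and has no critical point in a compact neighbourhood $O$ of $\Gamma$. The functions $\zeta_x=\zeta\circ\Psi_x$ are uniformly $C^{1+\alpha}$. By (C2) there is $c>0$ such that, up to a null set, $O$ is the union of
\[
O^u=\{x\in O:|\partial_u\zeta_x(0)|\ge c\,r(x)\}\ \text{ and }\ O^s=\{x\in O:|\partial_s\zeta_x(0)|\ge c\,r(x)\}.
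\]
Let $g=\log^+(1/|\zeta|)\in[0,\infty]$ on $O^u$, and $g=0$ elsewhere. Put $K=\log\Lambda+\eps$.

{\bf Claim:} $\limsup_{j\to\infty}g(f^{-j}x)/j\le K$ for a.e.\ $x$.

Apply Lemma~\ref{lem:partition} with $\mathcal Z=\{\{\zeta<0\},\{\zeta=0\},\{\zeta>0\}\}$. Let $x\in G$ and $y\in\xi(x)\setminus\{x\}$. By part (a) and (C3), the points $(u_j,s_j)=\Psi_{f^{-j}x}^{-1}(f^{-j}y)$, $j\ge0$, form a bounded backward model orbit. So they lie on the graphs $\W^u_{f^{-j}x}$, and
\begin{equation}\label{eq:uj}
\Lambda^{-j}|u_0|\le|u_j|\le e^{-\lambda j},\qquad u_0\neq0.
\end{equation}
By (C4), the slopes $t_j=|s_j/u_j|\le1$ satisfy
\[
t_j\le e^{-2\lambda}t_{j+1}+|u_{j+1}|^\alpha/r(f^{-j-1}x).
\]
Iterating gives $t_j=O(e^{-(\alpha\lambda-\eps)j})$. Taylor's formula now yields
\begin{equation}\label{eq:taylor}
\zeta(f^{-j}y)-\zeta(f^{-j}x)=u_j\Big(\partial_u\zeta_{f^{-j}x}(0)+O\big(e^{-(\alpha\lambda-\eps)j}\big)\Big).
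\end{equation}

We have also shown that $\xi(x)$ lies on a $C^1$ arc. At all but countably many of its points, a subset of a $C^1$ arc accumulates from two opposite directions. Suppose that $x$ is such a point of $\xi(x)$. Then there are $y^+,y^-\in\xi(x)$ whose coordinates $u_0^+$, $u_0^-$ have opposite signs. The model maps send graph to graph homeomorphically and fix $0$. So $u_j^+$ and $u_j^-$ have opposite signs for every $j$.

Let $j$ be large, with $f^{-j}x\in O^u$. The partial derivative in \eqref{eq:taylor} has modulus at least $c\,r(x)e^{-\eps j}$, which dominates the error term since $2\eps<\alpha\lambda$. So the increments \eqref{eq:taylor} for $y^+$ and $y^-$ have opposite signs. By \eqref{eq:uj}, both have modulus at least $c'e^{-Kj}$, with $c'>0$ independent of $j$. But $f^{-j}x$ and $f^{-j}y^\pm$ lie in the same element of $\mathcal Z$. This forces $|\zeta(f^{-j}x)|\ge c'e^{-Kj}$.

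Thus the measurable set on which the claim fails meets each $G\cap\xi(x)$ in a countable set. As $\mu_x|_G$ has no atoms, it meets $G$ in a null set. It is invariant, so it is null. This proves the claim.

By the claim and Poincar\'e recurrence, $g<\infty$ a.e. So
\[
\tilde g(x)=\sup_{j\ge0}\big(g(f^{-j}x)-(K+1)j\big)
\]
is finite a.e., with $0\le g\le\tilde g$ and $\tilde g\circ f^{-1}-\tilde g\le K+1$. The coboundaries of the truncations $\min\{\tilde g,N\}$ have the same upper bound and integral zero. By Fatou's lemma $\tilde g\circ f^{-1}-\tilde g$ is integrable, and by dominated convergence its integral is zero. Birkhoff's theorem gives $\tilde g(f^nx)/n\to0$, and so $g(f^nx)/n\to0$, as $n\to\pm\infty$. (This step is a form of Tanny's zero--one law \cite{Ta}.)

Reversing time gives the same conclusion with $O^s$ in place of $O^u$. Finally, $d(\cdot,\Gamma)$ is at least a constant times $|\zeta|$, and it is bounded below outside $O$.
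\end{proof}

By Theorem~\ref{thm:slow} we may replace $r(x)$ by the positive function
\[
\inf_{n\in\Z}e^{\eps|n|}\min\{r(f^nx),\tfrac12d(f^nx,\Sigma)\}.
\]
Properties (C1)--(C4) persist, so Lemma~\ref{lem:partition} holds for the new $r$. In addition,
\begin{enumerate}
\item[(C5)] $\N(x)\subset U_{a(x)}$, so that $f=f_{a(x)}$ on $\N(x)$.
\end{enumerate}
Model orbits with $|p_j|\le r(f^jx)$ now correspond exactly to orbits of $f$ that stay in the sets $\N(f^jx)$. In particular the arc
\[
W^u_\loc(x)=\Psi_x\big(\W^u_x\cap[-r(x),r(x)]^2\big)
\]
is the set of $y$ with $f^{-j}y\in\N(f^{-j}x)$ for all $j\ge0$. For such $y$ we have $d(f^{-j}y,f^{-j}x)\le e^{-\lambda j}|\Psi_x^{-1}y|$.

The \emph{unstable leaf} $W^u(x)=\bigcup_{n\ge0}f^n(W^u_\loc(f^{-n}x))$ is an increasing union of topological arcs. By an \emph{arc of} $W^u(x)$ we mean a subarc of one of them. The leaf may cross $\Sigma$ and have corners, but it is connected because $f$ is continuous, and $f(W^u(x))=W^u(fx)$. Stable leaves are defined symmetrically.

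\section{Boxes and strips}\label{sec_boxes}

We now construct rectangles in the manner of Katok \cite{Ka}. Put $\theta_n=100e^{-\lambda n}$, and fix $n_*$ with $\theta_{n_*}\le1/4$. For an integer $k\ge2$ let $b=1/(10k^2)$. The chart $\Psi_z$ depends continuously on $(z,L_z)$, and a.e.\ point is non--periodic. So up to a null set, $\{r\ge1/k\}$ is a countable union of sets $A$ of positive measure such that
\begin{itemize}
\item $A\cap f^{-n}(A)=\emptyset$ for $0<n<n_*$;
\item for $z,z'\in A$, the map $p\mapsto b^{-1}\Psi_z^{-1}\Psi_{z'}(bp)$ is defined on $[-5,5]^2$ and is within $1/100$ of the identity in the $C^1$ norm.
\end{itemize}
For each such $A$ pick $z_0\in A$ and let $R=\Psi_{z_0}([-b,b]^2)$. Dividing by $b$ gives coordinates $(u,s)\in[-1,1]^2$ on $R$. We call $(R,A)$, or just $R$, a \emph{box} of $\mu$. Letting $k$ vary, we have fixed countably many boxes, and a.e.\ point belongs to the set $A$ of arbitrarily small ones.

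Let $X_\mu$ be an invariant set of full measure on which the charts are defined, and whose points, in both directions of time, are generic for $\mu$ and visit each $A$ infinitely often. We replace each $A$ by $A\cap X_\mu$.

\begin{definition}
Let $(R,A)$ be a box.
\begin{itemize}
\item The \emph{plaques} of $z\in A$ are $W^u_R(z)=R\cap W^u_\loc(z)$ and $W^s_R(z)=R\cap W^s_\loc(z)$. They are graphs, over $u\in[-1,1]$ and $s\in[-1,1]$ respectively, of functions with modulus and slope at most $1/10$.
\item For $n\ge1$ and $z\in A\cap f^{-n}(A)$, the \emph{strip} of length $n$ through $z$ is the compact set
\[
V(z,n)=\{y\in R\cap f^{-n}(R):f^jy\in\N(f^jz)\text{ for }0\le j\le n\}.
\]
\item A \emph{horizontal path} of $R$ is a continuous path in $R$ joining the sides $u=\pm1$.
\item If $R'$ is a box, possibly of another measure, we write $R\xrightarrow{n}R'$ if every horizontal path of $R$ has a subpath whose image under $f^n$ is a horizontal path of $R'$. We add `\emph{via} $K$' if the subpath can always be found in the set $K$.
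\end{itemize}
\end{definition}

The last relation is the stretching along paths of \cite{PZ}. Such relations can be composed. By definition, strips can be concatenated:
\begin{equation}\label{eq:concat}
V(z,n)\cap f^{-n}\big(V(f^nz,m)\big)\subset V(z,n+m).
\end{equation}

\begin{lemma}\label{lem:strips}
Let $(R,A)$ be a box, $n\ge1$ and $z\in A\cap f^{-n}(A)$.
\begin{enumerate}
\item[(a)] If $y\in V(z,n)$ and $0\le j\le n$, then $d(f^jy,f^jz)\le2be^{-\lambda\min\{j,n-j\}}$.
\item[(b)] Two strips of the same length are equal or disjoint. So are two stable plaques, and two unstable plaques.
\item[(c)] Let $\gamma$ be a path in $R$ whose endpoints lie on opposite sides of $W^s_R(z)$, at horizontal distance at least $\theta_n$ from it. Then $\gamma$ has a subpath in $V(z,n)$ whose image under $f^n$ is a horizontal path within vertical distance $\theta_n$ of $W^u_R(f^nz)$. In particular, $R\xrightarrow{n}R$ via $V(z,n)$.
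\end{enumerate}
\end{lemma}

\begin{proof}
In the chart of any point of $A$, the box $R$ lies in $[-2b,2b]^2$. So (a) follows from \eqref{eq:cone} with $q_j=0$.

By (C1) and (C2), $\N(f^jz)$ contains the ball of radius $10be^{-\lambda\min\{j,n-j\}}$ around $f^jz$. Suppose that $V(z,n)$ meets $V(z',n)$. By (a), every $y\in V(z',n)$ then satisfies $d(f^jy,f^jz)\le6be^{-\lambda\min\{j,n-j\}}$, and so lies in $V(z,n)$. By symmetry the strips are equal. The same argument with half--infinite orbits applies to plaques. This proves (b).

For (c), view $\gamma$ in the chart at $z$, and let $F=F_{f^{n-1}z}\circ\dots\circ F_z$. Let $p$ be an endpoint of $\gamma$, and let $q\in\W^s_z$ have the same $s$--coordinate. Then $p-q$ is flat, with $|p-q|\ge b\theta_n/2$. So $Fp-Fq$ is flat, with $|Fp-Fq|\ge50b$, while $|Fq|\le2b$. The homeomorphism $F$ maps $\W^s_z$ onto $\W^s_{f^nz}$, so the endpoints of $F\gamma$ are on opposite sides of $\W^s_{f^nz}$. Hence $F\gamma$ runs from $u\le-48b$ to $u\ge48b$.

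Next let $p$ be any point of $\gamma$, and choose $q\in\W^u_z$ such that $Fp$ and $Fq$ have the same $u$--coordinate. Then $p-q$ is steep or zero. Since $|p|\le2b$ and $\W^u_z$ has slope at most $1/100$, this gives $|p-q|\le3b$. Hence $|Fp-Fq|\le3be^{-\lambda n}$.

So a subpath of $F\gamma$ crosses $[-2b,2b]^2$ from left to right, within $3be^{-\lambda n}$ of $\W^u_{f^nz}$. By \eqref{eq:cone}, the corresponding model orbits satisfy $|p_j|\le r(f^jz)$, so they are orbits of $f$. Passing to the coordinates of $R$ and to a further subpath gives (c). The last assertion holds because $\theta_n\le1/4$.
\end{proof}

Two arcs in $M$ \emph{cross} if neither contains an endpoint of the other and their intersection number modulo $2$ is one. Let $\mu$ and $\nu$ be ergodic measures of positive entropy. We write $\mu\to\nu$ if, for some $x\in X_\mu$ and $y\in X_\nu$, an arc of $W^u(x)$ crosses an arc of $W^s(y)$. The crossing need not be transverse, and it may take place on $\Sigma$. The next lemma should be compared with \cite[Section 3]{LT}.

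\begin{lemma}\label{lem:passage}
If $\mu\to\nu$, then for any boxes $(R,A)$ of $\mu$ and $(R',A')$ of $\nu$ there is $N\ge1$ such that $R\xrightarrow{N}R'$.
\end{lemma}

\begin{proof}
Let $\sigma^u\subset W^u(x)$ and $\sigma^s\subset W^s(y)$ be the crossing arcs. Take $k$ large with $z=f^{-k}x\in A$. Then $f^{-k}(\sigma^u)$ is a part $\{s=g(u),\ u_1\le u\le u_2\}$ of $W^u_R(z)$, in the interior of $R$. Similarly take $l$ such that $z'=f^ly\in A'$ and $f^l(\sigma^s)$ is a part $\{u=g'(s),\ s_1\le s\le s_2\}$ of $W^s_{R'}(z')$. For small $t>0$ define topological rectangles
\begin{align*}
T^u&=f^k\big(\{(u,s)\in R:u_1\le u\le u_2,\ |s-g(u)|\le t\}\big),\\
T^s&=f^{-l}\big(\{(u,s)\in R':s_1\le s\le s_2,\ |u-g'(s)|\le t\}\big).
\end{align*}
Call the sides coming from $u=u_i$ and from $s=s_i$, respectively, their \emph{ends}, and the other sides their \emph{flanks}. Fix $t$ so small that the ends of each rectangle miss the other rectangle.

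Let $\gamma$ be a path in $T^u$ joining its two ends. It is homotopic to $\sigma^u$ through such paths, so its intersection number with $\sigma^s$ is odd. Only finitely many of the maximal subpaths of $\gamma$ in $T^s$ meet $\sigma^s$, and their endpoints lie on the flanks of $T^s$. A subpath that returns to the same flank has even intersection number with $\sigma^s$. So some subpath of $\gamma$ in $T^s$ joins the two flanks.

Now take $m$ large with $f^{-m}z\in A$, and $m'$ large with $f^{m'}z'\in A'$. By Lemma~\ref{lem:strips}(c), each horizontal path of $R$ has a subpath that $f^{m+k}$ maps to a path $\gamma$ as above. The image under $f^l$ of the subpath joining the flanks satisfies the hypothesis of Lemma~\ref{lem:strips}(c) for $z'$ and $m'$. So we can take $N=m+k+l+m'$.
\end{proof}

A \emph{quadrilateral} of a box is the open set of points lying strictly between two distinct stable plaques and strictly between two distinct unstable plaques, cf.\ \cite{BCS}. The plaques of each kind are totally ordered, by Lemma~\ref{lem:strips}(b). Each plaque is a null set, since its forward or backward images shrink and the measure has no atoms. Discarding at most four extreme plaques, we see that a.e.\ point of $A$ lies in a quadrilateral.

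\begin{lemma}\label{lem:exit}
Let $\mu\ne\nu$ be ergodic measures of positive entropy, let $x\in X_\mu$, and let $Q$ be a quadrilateral in a box $R'$ of $\nu$.
\begin{enumerate}
\item[(a)] If $W^u(x)$ meets $Q$ and is not contained in $R'$, then $\mu\to\nu$.
\item[(b)] If $W^s(x)$ meets $Q$ and is not contained in $R'$, then $\nu\to\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Points of $W^u(x)$ are generic for $\mu$ in backward time, so $W^u(x)$ misses the unstable plaques of $\nu$. Follow $W^u(x)$ from a point of $Q$ until it first reaches $\partial R'$. This arc stays between the two unstable plaques of $Q$, so it ends on a side $u=\pm1$. It therefore crosses one of the two stable plaques of $Q$. Part (b) is symmetric.
\end{proof}

\section{Counting strips}\label{sec_count}

Let $\varphi:\Omega\to\R$ be H\"older continuous, and extend it to a bounded H\"older function on $M$. Its pressure
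\[
P(\varphi)=\sup_\mu\Big(h(\mu)+\int\varphi\,d\mu\Big)
\]
is finite by Lemma~\ref{lem:ruelle}. An \emph{equilibrium state} is an invariant probability measure attaining the supremum. In the proofs we subtract a constant from $\varphi$, so that $P(\varphi)=0$. We assume this throughout the section.

\begin{lemma}\label{lem:upper}
Let $R$ be a box, and let $K_1,\dots,K_m\subset R$ be pairwise disjoint compact sets such that $R\xrightarrow{n}R$ via each $K_i$. Then
\begin{enumerate}
\item[(a)] $\sum_i\exp(\min_{K_i}S_n\varphi)\le1$;
\item[(b)] each $K_i$ contains a fixed point of $f^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking nested subpaths, every finite itinerary through the $K_i$ is realised under $f^n$. So the compact set $\bigcap_{j\in\Z}f^{-jn}(\bigcup_iK_i)$ factors continuously onto the full shift on $m$ symbols. Take the Bernoulli measure with weights proportional to $\exp(\min_{K_i}S_n\varphi)$. Lift it to an $f^n$--invariant measure, and average its images under $f^j$, $0\le j<n$. The resulting $f$--invariant measure $\nu$ satisfies
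\[
0\ge n\Big(h(\nu)+\int\varphi\,d\nu\Big)\ge\log\sum_i\exp\big(\min_{K_i}S_n\varphi\big).
\]

Part (b) is the fixed point theorem of \cite{PZ}, and we recall its proof. The compact set $\{y\in K_i\cap f^{-n}(R):u(f^ny)=u(y)\}$ meets every horizontal path. So it contains a continuum joining the sides $s=\pm1$, and $s\circ f^n-s$ has a zero on this continuum.
\end{proof}

Let $(R,A)$ be a box. We allow $A$ to be replaced by any subset of positive measure, which does not affect Lemma~\ref{lem:strips}. For a strip $V$ of length $n$ put $w(V)=\exp(\min_VS_n\varphi)$. Let $Z_n$ be the sum of $w(V)$ over the distinct strips of length $n$. By Lemmas~\ref{lem:strips} and~\ref{lem:upper} we have $Z_n\le1$. So
\[
Z(t)=\sum_{n\ge1}Z_nt^n
\]
is finite and positive for $0<t<1$.

\begin{lemma}\label{lem:lower}
If $(R,A)$ is a box of an ergodic equilibrium state $\mu$ of positive entropy, then $\liminf_{t\uparrow1}(1-t)Z(t)>0$.
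\end{lemma}

\begin{proof}
A typical orbit can be cut into strips in exponentially many ways, and we count all of them. By Lemma~\ref{lem:strips}(a) there is $D$, independent of $n$, such that $S_n\varphi$ oscillates by at most $D$ on each strip of length $n$. Let $\beta=\mu(A)/2$. Fix $t\in(0,1)$ and put $q=1/(2e^DZ(t))$.

Let $\eta>0$. By Lemma~\ref{lem:strips}(a), for every $\rho>0$ there is $k$ such that
\[
V(x,N)\cap\Omega\subset f^{-k}\big(B_{N-2k}(f^kx,\rho)\big)
\]
for all strips with $N>2k$. Recall that $\int\varphi\,d\mu=-h(\mu)$. By the theorems of Brin--Katok and Birkhoff, there is $G\subset A$ of positive measure such that, for all large $N$ and all $x\in G_N:=G\cap f^{-N}(A)$,
\begin{equation}\label{eq:typical}
\mu(V(x,N))\le e^{\eta N+S_N\varphi(x)},\qquad\#\{0<i<N:f^ix\in A\}\ge\beta N .
\end{equation}
By ergodicity, $\mu(G_N)\ge\beta\mu(G)$ for infinitely many $N$. Take such an $N$, large.

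Let $\mathbf V=(V_1,\dots,V_j)$ be a sequence of strips with specified lengths $n_1,\dots,n_j$ adding up to $N$. Put $\tau_0=0$ and $\tau_i=n_1+\dots+n_i$. Let $[\mathbf V]$ be the set of $x\in G_N$ with $f^{\tau_{i-1}}x\in A\cap V_i$ for $1\le i\le j$. For such $x$ we have $V_i=V(f^{\tau_{i-1}}x,n_i)$ by Lemma~\ref{lem:strips}(b), and hence $[\mathbf V]\subset V(x,N)$ by \eqref{eq:concat}. So \eqref{eq:typical} gives
\[
\mu([\mathbf V])\le e^{\eta N}\prod_{i=1}^je^Dw(V_i).
\]
On the other hand, let $x\in G_N$. Every set of $j-1$ times in $(0,N)$ at which $x$ visits $A$ determines a sequence $\mathbf V$ of $j$ strips with $x\in[\mathbf V]$. Give this sequence the weight $q^j$. By \eqref{eq:typical} and the binomial theorem, the weights at $x$ add up to at least $q(1+q)^{\beta N}$. Therefore
\[
q(1+q)^{\beta N}\mu(G_N)\le\sum_{\mathbf V}q^{j(\mathbf V)}\mu([\mathbf V])
\le e^{\eta N}t^{-N}\sum_{j\ge1}\big(qe^DZ(t)\big)^j=e^{\eta N}t^{-N}.
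\]
Let $N\to\infty$ and then $\eta\to0$. We get $q\le t^{-1/\beta}-1$. By the definition of $q$, it follows that $\liminf_{t\uparrow1}(1-t)Z(t)\ge\beta/(2e^D)$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $\mu_0$ and $\mu_1$ be ergodic equilibrium states of $\varphi$, both of positive entropy. If $\mu_0\to\mu_1$ and $\mu_1\to\mu_0$, then $\mu_0=\mu_1$.
\end{proposition}

\begin{proof}
Suppose that $\mu_0\ne\mu_1$, and take boxes $(R_i,A_i)$ of $\mu_i$. By Lemma~\ref{lem:passage}, we have $R_0\xrightarrow{N_0}R_1\xrightarrow{N_1}R_0$ for some $N_0,N_1$.

As in \cite[Section 4]{LT}, we tell the two measures apart by Birkhoff sums. Choose a bounded Lipschitz function $\psi$ with $\int\psi\,d\mu_0=-2$ and $\int\psi\,d\mu_1=2$. After shrinking $A_0$ and $A_1$, there is $l_0$ such that for all $l\ge l_0$,
\begin{equation}\label{eq:marker}
S_l\psi(f^{-l}z)\le-l\quad(z\in A_0),\qquad S_l\psi(z)\ge l\quad(z\in A_1).
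\end{equation}
Let $Z^i_n$ and $Z^i(t)$ refer to the strips of these smaller sets. By Lemma~\ref{lem:strips}(a) there is $D$ such that $\sum_{j<n}|\psi(f^jy)-\psi(f^jz)|\le D$ whenever $y\in V(z,n)$, in either box. Fix an integer $L>N_0+l_0+D$.

Fix $n$. For $0<k<n$, a strip $V$ of length $k$ in $R_0$, and a strip $V'$ of length $n-k$ in $R_1$, put
\[
K(k,V,V')=V\cap f^{-k-N_0}(V').
\]
Then $R_0\xrightarrow{n+N_0+N_1}R_0$ via this set. For a fixed $k$ these sets are pairwise disjoint.

They are also disjoint for indices $k$, $k'$ with $k'-k\ge L$. Indeed, suppose that $y$ is a common point. Put $l=k'-k-N_0$, and consider $S_l\psi(f^{k+N_0}y)$. This sum runs over the last $l$ steps of a strip of $R_0$ of length $k'$, so it is at most $-l+D$ by \eqref{eq:marker}. It also runs over the first $l$ steps of a strip of $R_1$, so it is at least $l-D$. This contradicts $l>D$.

Apply Lemma~\ref{lem:upper}(a) to each residue class of $k$ modulo $L$. We obtain
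\[
\sum_{0<k<n}Z^0_kZ^1_{n-k}\le C:=Le^{(N_0+N_1)\sup|\varphi|}\qquad\text{for all }n.
\]
So $Z^0(t)Z^1(t)\le C/(1-t)$. But Lemma~\ref{lem:lower} gives $c>0$ with $Z^0(t)Z^1(t)\ge c/(1-t)^2$ for $t$ near $1$, a contradiction.
\end{proof}

\section{Equilibrium states and measures of maximal entropy}\label{sec_main}

We start with the case where $f$ is \emph{transitive}, that is, some forward orbit is dense in $X$. For diffeomorphisms and $\varphi=0$ the next result is the theorem of \cite{LT}.

\begin{theorem}\label{thm:transitive}
If $f$ is piecewise $C^{1+}$ and transitive, then each H\"older potential has at most one ergodic equilibrium state of positive entropy.
\end{theorem}

\begin{proof}
Let $\mu\ne\nu$ be ergodic measures of positive entropy. By Proposition~\ref{prop:local} and symmetry, it suffices to show that $\mu\to\nu$.

Take a box $R$ of $\mu$ and $p$ with $R\xrightarrow{p}R$. Take $\delta>0$ smaller than the distance between the images of the sides $u=\pm1$ under $f^i$, for each $0\le i<p$. Then all forward images of a horizontal path have diameter greater than $\delta$. Each leaf $W^u(x)$, $x\in X_\mu$, contains a forward image of an unstable plaque of $R$, so $\diam W^u(x)>\delta$.

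Now reverse time, use a box of $\nu$, and decrease $\delta$ if necessary. All backward images of the stable plaques of this box then have diameter greater than $\delta$. Any neighbourhood $O$ of a point of $X_\nu$ contains a forward image of such a plaque. So $\diam f^{-n}(O)>\delta$ for all large $n$.

Choose quadrilaterals $Q_\mu$ and $Q_\nu$ in boxes of $\mu$ and $\nu$ of diameter less than $\delta$, such that $Q_\nu$ meets $X_\nu$. Let $O$ be an open disc around a point of $X_\nu$, with $\overline O\subset Q_\nu$. By transitivity, $f^{-n}(O)$ meets $Q_\mu$ for arbitrarily large $n$. This set is connected and too large to lie in $Q_\mu$. So it contains a point $y$ of one of the four plaques bounding $Q_\mu$.

If this plaque is stable, replace $y$ by its intersection with one of the two unstable plaques. This moves $f^ny$ by an exponentially small amount, so $f^ny\in Q_\nu$ still holds if $n$ is large. In either case, a leaf $W^u(x)$ with $x\in X_\mu$ meets $Q_\nu$. Lemma~\ref{lem:exit}(a) gives $\mu\to\nu$.
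\end{proof}

Without transitivity we need a lower bound on the size of leaves that does not depend on the equilibrium state. It comes from a gap in the pressure.

\begin{theorem}\label{thm:finite}
Let $f$ be piecewise $C^{1+}$ and satisfy \eqref{AE}. Let $\varphi$ be a H\"older potential such that
\[
\sup_\nu\int\varphi\,d\nu<P(\varphi),
\]
where $\nu$ ranges over the invariant probability measures. Then the number of ergodic equilibrium states of $\varphi$ is finite and non--zero. If $f$ is transitive, it is one.
\end{theorem}

Under this hypothesis every equilibrium state has positive entropy.

\begin{lemma}\label{lem:large}
In the setting of Theorem~\ref{thm:finite} there is $\delta_0>0$ such that every ergodic equilibrium state $\mu$ satisfies
\[
\mu\{x:\diam W^u(x)\le\delta_0\}\le\tfrac13,\qquad\mu\{x:\diam W^s(x)\le\delta_0\}\le\tfrac13 .
\]
\end{lemma}

\begin{proof}
By symmetry we only treat unstable leaves. Normalise $P(\varphi)=0$. Since $\frac1m\max_\Omega S_m\varphi$ tends to $\sup_\nu\int\varphi\,d\nu$, there is $\kappa>0$ such that $S_m\varphi\le-\kappa m$ on $\Omega$ for all large $m$. Every equilibrium state then has entropy at least $\kappa$.

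Let $\eta=\kappa/20$. Take $\delta$ as in \eqref{AE}, and so small that $\varphi$ varies by at most $\eta$ over distances $\le\delta$. By the variational principle there is $C_0\ge1$ such that, for each $l\ge1$, the Bowen balls around a maximal $(l,\delta/2)$--separated set form a cover $\mathcal U_l$ of $\Omega$ by sets of $d_l$--diameter $\le\delta$, with
\begin{equation}\label{eq:cover}
\sum_{U\in\mathcal U_l}\exp\big(\sup_US_l\varphi\big)\le C_0e^{2\eta l}.
\end{equation}
Fix $m$ with $C_0\le e^{\eta m}$ and $S_m\varphi\le-\kappa m$ on $\Omega$. Choose $\delta_0$ such that subsets of $\Omega$ of diameter $\le\delta_0$ have $d_m$--diameter $\le\delta$. None of these choices involves a measure.

Let $\mu$ be an ergodic equilibrium state, and suppose that the set $B=\{x:\diam W^u(x)\le\delta_0\}$ has $\mu(B)>1/3$. Apply Lemma~\ref{lem:partition} with this $\eta$. Shrink $G$ so that $S_n\varphi\ge-n(h(\mu)+\eta)$ on $G$ for all large $n$. Choose $x\in G$ with $\mu_x(G)>0$ whose forward orbit visits $B$ with frequency $\mu(B)$. The set $Y=G\cap\xi(x)$ lies in $W^u(x)$, by Lemma~\ref{lem:partition}(a).

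Let $E_n$ be a maximal subset of $Y$ whose points have mutual $d_n$--distances greater than $\delta$. By \eqref{AE}, $Y$ is covered by at most $Ce^{\eta n}\#E_n$ balls $B_n(y,\rho)$ with $y\in Y$. By Lemma~\ref{lem:partition}(b), $\#E_n\ge ce^{n(h(\mu)-2\eta)}$ for some $c>0$. Hence
\begin{equation}\label{eq:leaflower}
\sum_{y\in E_n}e^{S_n\varphi(y)}\ge ce^{-3\eta n}\qquad\text{for large }n.
\end{equation}

For an upper bound, select from left to right disjoint intervals $[j,j+m)\subset[0,n)$ with $f^jx\in B$ that cover all visits of $x$ to $B$ in $[0,n-m]$. For large $n$ their total length is at least $n/3$. Their complement in $[0,n)$ consists of at most $n/m+1$ intervals.

On a selected interval we have $f^j(Y)\subset W^u(f^jx)$, so all orbits from $Y$ stay within $\delta$ of each other. For each complementary interval $[i,i+l)$, assign to $y\in E_n$ an element of $\mathcal U_l$ containing $f^iy$. These elements determine $y$. By \eqref{eq:cover},
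\[
\sum_{y\in E_n}e^{S_n\varphi(y)}\le e^{-\kappa n/3}\,C_0^{n/m+1}e^{2\eta n}\le C_0e^{(3\eta-\kappa/3)n}.
\]
This contradicts \eqref{eq:leaflower}, because $6\eta<\kappa/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Entropy is upper semicontinuous, so the equilibrium states form a non--empty compact set. Almost every ergodic component of an equilibrium state is again one. This gives existence, and the transitive case follows from Theorem~\ref{thm:transitive}.

Suppose that there are distinct ergodic equilibrium states $\mu_1,\mu_2,\dots$. We may assume that they converge to an equilibrium state $\mu$. Consider all quadrilaterals in boxes of diameter less than $\delta_0$, for all ergodic equilibrium states. Their union is open, and has full measure for each ergodic equilibrium state, hence also for $\mu$. So finitely many of them, $Q_1,\dots,Q_p$, satisfy $\mu(\bigcup_iQ_i)>2/3$. Let $\nu_i$ be the measure to which $Q_i$ belongs.

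Since $\bigcup_iQ_i$ is open, there is $k$ with $\mu_k(\bigcup_iQ_i)>2/3$ and $\mu_k\notin\{\nu_1,\dots,\nu_p\}$. By Lemma~\ref{lem:large}, some $Q_i$ contains a point $x\in X_{\mu_k}$ whose stable and unstable leaves both have diameter greater than $\delta_0$. Lemma~\ref{lem:exit} gives $\mu_k\to\nu_i$ and $\nu_i\to\mu_k$. This contradicts Proposition~\ref{prop:local}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:mme}
Let $f$ be a piecewise analytic surface homeomorphism or, more generally, a piecewise $C^\infty$ one satisfying \eqref{M}. Assume that its non--wandering set is compact and that $\htop(f)>0$. Then
\begin{enumerate}
\item[(a)] the number of ergodic measures of maximal entropy is finite and non--zero;
\item[(b)] if $f$ is transitive, the measure of maximal entropy is unique;
\item[(c)] there is $p\ge1$ such that
\[
\liminf_{n\to\infty,\ p\mid n}e^{-n\htop(f)}\,\#\{x:f^nx=x\}>0 .
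\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:mult} and Proposition~\ref{prop:AE}, Theorem~\ref{thm:finite} applies to the constant potential $\varphi=-\htop(f)$. This gives (a) and (b).

For (c), take a box of an ergodic measure of maximal entropy. The number of strips of length $n$ is $Z_ne^{n\htop(f)}$. Recall that $Z_n\le1$. By Lemma~\ref{lem:lower} there is $c\in(0,1)$ such that the set $E=\{n:Z_n\ge c\}$ satisfies $\sum_{n\in E}t^n\ge c/(1-t)$ for $t$ near $1$. Fix $T$ with $e^{-T}<c$, and take $t=1-T/N$. For large $N$ this gives
\[
\#(E\cap[1,N])\ge(c-e^{-T})N/T .
\]
So $E$ has positive lower density. By Schnirelmann's theorem, see \cite{NN}, for such a set there is $J$ such that every large multiple $n$ of $p=\gcd E$ is a sum $n_1+\dots+n_j$ of $j\le J$ elements of $E$.

Let $V_i$ range over the strips of length $n_i$. The compact sets
\[
V_1\cap f^{-n_1}(V_2)\cap\dots\cap f^{-(n_1+\dots+n_{j-1})}(V_j)
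\]
are pairwise disjoint, and there are at least $c^Je^{n\htop(f)}$ of them. We have $R\xrightarrow{n}R$ via each one, so Lemma~\ref{lem:upper}(b) completes the proof.
\end{proof}

\begin{remark}
Let $g:\R\to\R$ be continuous, and analytic up to the endpoints on each interval of a locally finite subdivision. If $g$ has period one, then $(x,y)\mapsto(x+y+g(x),\,y+g(x))$ is a piecewise analytic homeomorphism of the torus. If $b\ne0$ and $\liminf_{|x|\to\infty}|g(x)/x|>1+|b|$, then $(x,y)\mapsto(g(x)+by,\,x)$ is a piecewise analytic homeomorphism of the plane with compact non--wandering set. Indeed, a point outside a large square has a neighbourhood that escapes to infinity, forwards if $|x|\ge|y|$ and backwards if $|y|\ge|x|$. So Theorem~\ref{thm:mme} applies to these maps whenever their entropy is positive. This includes the family in the introduction, for $b,c_2\ne0$.
\end{remark}

Finally, consider a convex billiard table whose boundary is $C^1$ and consists of finitely many closed analytic arcs of positive curvature. Where the curvature jumps, the billiard map is not differentiable, and its branches need not extend smoothly to the boundary of the phase space. The following lemma, proved in the appendix, deals with this.

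\begin{lemma}\label{lem:billiard}
The billiard map of such a table lifts to a piecewise analytic homeomorphism of a compact set. This set is obtained from the phase space by replacing finitely many fixed points with invariant circles.
\end{lemma}

Circle homeomorphisms have zero entropy. So the two maps have the same ergodic measures of positive entropy, and Theorem~\ref{thm:mme} gives the following.

\begin{corollary}
If the billiard map of such a table has positive topological entropy, then the number of its ergodic measures of maximal entropy is finite and non--zero.
\end{corollary}

\section*{Appendix}

Here we prove Lemma~\ref{lem:billiard}. Let $\gamma:\R/\ell\Z\to\R^2$ parametrise the boundary by arc length, counterclockwise. Let $J$ be the set of parameters where two arcs meet; by subdividing, we may assume that $\#J\ge3$. The phase space and the space of chords are the annuli
\[
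Y=\R/\ell\Z\times[0,\pi],\qquad Y'=\{(s,t):s\le t\le s+\ell\}\big/\Z(\ell,\ell).
\]
Let $\vartheta_0(s,t)$ and $\vartheta_1(s,t)$ be the angles that the chord makes with the boundary at $\gamma(s)$ and $\gamma(t)$. They equal $0$ when $t=s$ and $\pi$ when $t=s+\ell$. By strict convexity,
\[
G_0(s,t)=(s,\vartheta_0),\qquad G_1(s,t)=(t,\vartheta_1)
\]
are homeomorphisms $Y'\to Y$. The billiard map is $G_1\circ G_0^{-1}$, and it fixes $\partial Y$ pointwise.

\begin{proof}[Proof of Lemma~\ref{lem:billiard}]
The lines $s\in J$ and $t\in J$ cut $Y'$ into finitely many polygons. Inside them,
\[
\det DG_0=\frac{\sin\vartheta_1}{|\gamma(t)-\gamma(s)|},\qquad
\det DG_1=\frac{\sin\vartheta_0}{|\gamma(t)-\gamma(s)|}.
\]
The curvature is bounded away from $0$ and $\infty$, so $\sin\vartheta_i$ and $|\gamma(t)-\gamma(s)|$ are comparable to $\min\{t-s,\,s+\ell-t\}$. Both Jacobians are therefore bounded away from $0$ and $\infty$.

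Near the diagonal, put $\Delta=(\gamma(t)-\gamma(s))/(t-s)$. Then
\[
\vartheta_0=\arg\Delta-\arg\gamma'(s),\qquad\vartheta_1=\arg\gamma'(t)-\arg\Delta .
\]
If $s$ and $t$ belong to the same analytic arc, $\Delta$ is analytic and non--zero. The boundary $t=s+\ell$ is treated in the same way. So on each closed polygon, $G_i$ extends to an analytic local diffeomorphism near every point other than $(c,c)$ and $(c,c+\ell)$, $c\in J$.

Blow up these points in the cylinder containing $Y'$, and blow up the points $(c,0)$ and $(c,\pi)$ in the cylinder containing $Y$. Let $X'$ and $X$ be the closures of the lifts of the open annuli. Each exceptional circle consists of the directions pointing into the annulus, with the two boundary directions identified.

We examine $G_0$ near $(c,c)$, with $c=0$; the other cases are the same. Polar coordinates $(s,t)=(\varrho\cos\omega,\varrho\sin\omega)$ are local analytic coordinates on the blow--up. There are three sectors,
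\[
s\le t\le0,\qquad s\le0\le t,\qquad0\le s\le t .
\]
On each of them, $\Delta$ extends analytically in $(\varrho,\omega)$ across the boundary. For the outer sectors we have seen this already. In the middle one, $\gamma(t)-\gamma(s)$ is analytic and divisible by $\varrho$, and $t-s=\varrho(\sin\omega-\cos\omega)$ with a non--vanishing second factor.

As $\gamma$ is $C^1$, we have $\Delta=\gamma'(0)$ at $\varrho=0$. Hence $G_0=\varrho\,v(\varrho,\omega)$, where $v$ is continuous, and analytic on each closed sector. Moreover $v\ne0$, because $\|G_0\|$ is comparable to $|s|+(t-s)$, and so to $\varrho$. In polar coordinates on the target, $G_0$ becomes
\[
(\varrho,\omega)\mapsto(\varrho\|v\|,\ \arg v),
\]
with Jacobian $\det DG_0/\|v\|$. This is positive up to and including $\varrho=0$. So $\omega\mapsto\arg v(0,\omega)$ is strictly increasing across the three sectors, and it sends the two boundary directions to the two boundary directions.

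It follows that $G_0$ and $G_1$ lift to homeomorphisms $X'\to X$. On each lifted closed polygon they are injective and extend to analytic local diffeomorphisms, so they extend to analytic diffeomorphisms of a neighbourhood. The lift of $G_1\circ G_0^{-1}$ is therefore piecewise analytic, its pieces being the images under $G_0$ of the open polygons. It preserves each exceptional circle.
\end{proof}

\end{document}
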